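\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\vep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\ef}{\mathfrak{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Gravitational collapse of a viscous gas]{Construction of free-fall gravitational collapse for the Navier--Stokes--Poisson system in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

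\begin{document}

\begin{abstract}
We construct smooth solutions of the Navier--Stokes--Poisson system on $\Tb^3$ that collapse under their own gravity in finite time. The pressure is $A\rho^\gamma$ with any $1\le\gamma<4/3$. The viscosity is $\mu\rho^\delta$ with any $\mu\ge0$ and $0\le\delta<5/6$. For every large integer $k$ we obtain the final profile
$$\rho(x,T)\sim\frac{2}{4k+3}\,|x|^{-\frac{12k}{4k+3}}\quad\text{as } x\to0.$$
The collapse is stable, up to finite codimension, under perturbations with no symmetry. As far as we know, this is the first construction of a smooth gravity-driven collapse for a viscous gas. The stability statement also appears to be new for the Euler--Poisson system.
\end{abstract}

\maketitle

\section{Introduction}

We study the formation of singularities in the system
\begin{equation}\label{NSP}
\left\{\begin{aligned}
&\pa_t\rho+\dv(\rho u)=0,\\
&\rho(\pa_tu+u\cdot\nabla u)+A\nabla\rho^\gamma+\rho\nabla\Phi=\mu\dv\big(\rho^\delta S(u)\big),\\
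&\Delta\Phi=\rho-\langle\rho\rangle,
\end{aligned}\right.\qquad x\in\Tb^3=(\Rb/2\pi\mathbb Z)^3 .
\end{equation}
Here $\rho>0$ is the density of a self-gravitating gas, $\langle\rho\rangle$ is its mean, $u$ is the velocity, and
$$S(u)=\nabla u+\nabla u^{\top}+\lambda(\dv u)\,\mathrm{Id}.$$
The constants satisfy $A>0$, $\mu\ge0$ and $\lambda\ge-\frac23$. The case $\delta=0$ is that of constant viscosity, and $\mu=0$ gives the Euler--Poisson system. Pressure and viscosity both resist compression. The question is whether gravity can overcome them and drive the density of a smooth solution to infinity in finite time.

\subsection{What is known}

\noindent\textbf{Collapse of an inviscid gas.} When $\mu=0$ the critical exponent is $\gamma=4/3$, at which there are homologous collapsing solutions \cite{GW}. Below it, two mechanisms have been established.

In the first, pressure and gravity have the same size and the solution is exactly self-similar. Such solutions were constructed by Guo--Had\v zi\'c--Jang \cite{GHJ2} for $\gamma=1$ and by Guo--Had\v zi\'c--Jang--Schrecker \cite{GHJS1} for $1<\gamma<4/3$; see also Sandine \cite{San}. The isothermal solution is stable under radial perturbations \cite{GHJS2}.

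In the second, the gas falls almost like pressureless dust \cite{Tol,Pen}. This is the result closest to ours: for $1<\gamma<4/3$, Guo--Had\v zi\'c--Jang \cite{GHJ1} constructed radial stars which follow a dust solution whose density is sufficiently flat at the center. They solve the equations starting from the singularity. The initial data are therefore an output of the construction, and no stability is obtained.

\smallskip
\noindent\textbf{Singularities in a viscous gas.} For viscous stars, Jang--Tice \cite{JT} proved that the Lane--Emden equilibria are unstable when $6/5<\gamma<4/3$. Luo--Xin--Zeng \cite{LXZ} proved radial stability when $4/3<\gamma<2$. Without gravity, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} constructed implosions for the Navier--Stokes equations. These were extended to further exponents in \cite{BCG} and to nonradial data on $\Tb^3$ and $\Rb^3$ in \cite{CGSS}. Chen--Liu--Zhu \cite{CLZ} treated viscosities $\rho^\delta$ with $\delta$ below a threshold depending on $\gamma$. Implosions are focusing compression waves in which pressure acts at leading order. We know of no construction of a smooth collapse driven by gravity when $\mu>0$.

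\smallskip
\noindent\textbf{Flat blowup in the Keller--Segel system.} Our starting point is the work of Nguyen--Nouaili--Zaag \cite{NNZ} on the overdamped analogue of \eqref{NSP}. They linearize around the spatially homogeneous blowup solution and observe that its inflow shifts the spectrum. A neutral polynomial mode then selects a scale on which diffusion is negligible and the profile solves a first order equation. The monotonicity of that profile yields damping in $L^2$ spaces with power weights, so a spectral theory of the full linearized operator is not needed. Liu--Wang--Zhou \cite{LWZ} used related profiles for a model with logistic damping.

\subsection{Main result}
Let $1\le\gamma<\frac43$ and $0\le\delta<\frac56$. Every large integer $k$ then satisfies
\begin{equation}\label{beta}
\beta:=\frac23+\frac1{2k}\;<\;\beta_*:=\min\Big\{2-\gamma,\ \frac32-\delta\Big\}.
\end{equation}
Note that $\frac23<\beta<1$. For $x\in\Rb^3$ and $t\le T$, let $\tau=\tau(x,t)\ge T-t$ be the solution of
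\begin{equation}\label{tau}
\big(\tau-(T-t)\big)\,\tau^{4k/3}=|x|^{2k},
\end{equation}
and set
\begin{equation}\label{dust}
\rho_d=\frac{2}{\tau\big((4k+3)\tau-4k(T-t)\big)},\qquad u_d=-\frac{2x}{3\tau}.
\end{equation}
We identify $\Tb^3$ with $[-\pi,\pi)^3$.

\begin{theorem}[Gravitational collapse for \eqref{NSP}]\label{main}
Let $1\le\gamma<\frac43$, $0\le\delta<\frac56$, $A>0$, $\mu\ge0$, $\lambda\ge-\frac23$, and let $k$ satisfy \eqref{beta}. Put $\sigma=\frac{\beta_*-\beta}{3\beta}$. There are integers $m,n_*$ and constants $C,T_0>0$ such that, for each $T\in(0,T_0]$, there exist smooth functions $\rho_*>0$ and $u_*$ on $\Tb^3$, a number $r_0>0$, and a space $Y\subset C^\infty(\Tb^3;\Rb\times\Rb^3)$ of dimension $n_*$ with the following property.

For every smooth $(\psi_0,v_0)$ with $\|(\psi_0,v_0)\|_{H^m}\le r_0$, there is $(\psi_1,v_1)\in Y$ such that the solution of \eqref{NSP} with data
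$$\rho(0)=\rho_*e^{\psi_0+\psi_1},\qquad u(0)=u_*+v_0+v_1$$
is smooth on $\Tb^3\times[0,T)$, blows up at time $T$ at the origin only, and satisfies:
\begin{itemize}
\item[(i)] \textup{(Free-fall rate)} Both $(T-t)^2\rho(0,t)$ and $(T-t)^2\|\rho(t)\|_{L^\infty}$ tend to $\frac23$ as $t\to T$.
\item[(ii)] \textup{(Intermediate profile)} For $|x|\le1$ and $0\le t<T$,
\begin{equation}\label{profile}
\Big|\log\frac{\rho}{\rho_d}\Big|+\tau^{1-\beta}|u-u_d|\le C\,\tau^{\sigma\beta}.
\end{equation}
\item[(iii)] \textup{(Final profile)} As $t\to T$, the pair $(\rho,u)(t)$ converges in $C^1_{\rm loc}(\Tb^3\setminus\{0\})$. As $x\to0$, the limit satisfies
$$\rho(x,T)=\frac{2+O(|x|^\sigma)}{4k+3}\,|x|^{-\frac{12k}{4k+3}},\qquad 
u(x,T)=-\frac23\Big(\frac{x}{|x|}+O(|x|^\sigma)\Big)|x|^{-\frac{2k-3}{4k+3}} .$$
\end{itemize}
\end{theorem}

\begin{remark}[The exponent $4/3$]
By \eqref{profile} on the shell $|x|\approx(T-t)^\beta$, the kinetic energy satisfies $\int\rho|u|^2\gtrsim(T-t)^{5\beta-4}$ for $t$ near $T$. This diverges when $k\ge4$. Without gravity, the energy inequality forbids such behavior. It also forbids it for \eqref{NSP} when $\gamma>\frac43$, since
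$$\int|\nabla\Phi|^2\lesssim\|\rho\|_{L^{6/5}}^2\le\|\rho\|_{L^1}^{2/3}\int\rho^{4/3}.$$
So the threshold $\frac43$ is optimal for blowup of the kinetic energy. The bound $\delta<\frac56$ is the scaling limit of our mechanism, and we make no claim beyond it.
\end{remark}

\begin{remark}[Stability without symmetry]
The elements of $Y$ are supported in $\{|x|\lesssim T^\beta\}$, and $(\psi_0,v_0)$ is an arbitrary small perturbation. In particular, there are collapsing solutions with nonzero vorticity and no symmetry. For $\mu=0$, the theorem shows that the dust-like mechanism of \cite{GHJ1} is stable with finite codimension, and that it also occurs for $\gamma=1$.
\end{remark}

\begin{remark}[What is not treated]
We do not compute $n_*$. We work with a periodic gas of positive density, whereas \cite{GHJ1} treats a vacuum boundary and follows the star beyond the first singular time. In the borderline case $\beta=\beta_*$ one may expect logarithmic corrections as in \cite{NNZ}; we do not address it.
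\end{remark}

\subsection{Strategy of the analysis}

\noindent - \textit{Choice of the profile.} As in \cite{NNZ}, we choose the spatial scale so that a polynomial mode of the linearization around the homogeneous collapse is neutral. This gives the scale $(T-t)^\beta$ and the profile \eqref{dust}. On this scale, pressure and viscosity are small.

\smallskip
\noindent - \textit{Weighted damping.} The function $\tau$ is the time left before the dust particle at $x$ reaches the center; it also appears in the Lagrangian analysis of \cite{GHJ1}. We use its powers as weights. Because the profile is monotone, derivatives of order $j$ are damped at a rate proportional to $j/\tau$. This holds in the inner, intermediate and outer regions of the profile simultaneously (Lemma \ref{damp}).

\smallskip
\noindent - \textit{Loss of derivatives.} Pressure and viscosity are small, but they are of higher order than the dust equations. The dust energy controls $m$ derivatives of $u$ and only $m-1$ derivatives of $\rho$. We add a term containing $m$ derivatives of $\rho$, whose weight combines the sound speed and the viscosity (Lemma \ref{energy}).

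\smallskip
\noindent - \textit{Finite dimensional reduction.} The gravitational field is nonlocal, so without symmetry the low modes are not explicit. Here we follow the scheme of \cite{MRRS,CGSS}. The linearized operator is dissipative up to a compact operator, and its finitely many unstable modes are controlled by Brouwer's theorem.

\smallskip
Section \ref{sec2} derives the profile. Section \ref{sec3} contains the linear theory and the bootstrap regime. Section \ref{sec4} closes the bootstrap and proves Theorem \ref{main}.

\section{Derivation of the blowup profile}\label{sec2}

This paragraph is formal and serves only as motivation. The equations on $\Rb^3$ have the homogeneous solution
$$\rho=\tfrac23(T-t)^{-2},\qquad u=-\tfrac23\,x\,(T-t)^{-1}.$$
Drop pressure and viscosity, and linearize around it in the variables $y=x/(T-t)^\beta$ and $s=-\log(T-t)$; compare Hunter \cite{Hun}. The relative perturbation $\psi$ of the density satisfies
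$$(D-1)\big(D+\tfrac23\big)\psi=0,\qquad D=\pa_s+\big(\beta-\tfrac23\big)\,y\cdot\nabla .$$
The growing mode $|y|^{2k}$ has eigenvalue $1-2k(\beta-\frac23)$, which vanishes exactly when $\beta=\frac23+\frac1{2k}$. In the remaining time, sound travels a distance $(T-t)^{2-\gamma}$ and momentum diffuses over a distance $(T-t)^{3/2-\delta}$. Condition \eqref{beta} says that both are much smaller than $(T-t)^\beta$. We therefore look for a dust solution at this scale. From now on all arguments are rigorous.

\begin{lemma}[The profile]\label{lemdust}
The pair \eqref{dust}, with $\nabla\Phi_d=\frac29x\tau^{-2}$, solves on $\Rb^3\times(-\infty,T)$
$$\pa_t\rho_d+\dv(\rho_du_d)=0,\qquad \pa_tu_d+u_d\cdot\nabla u_d+\nabla\Phi_d=0,\qquad\Delta\Phi_d=\rho_d .$$
It is smooth for $t\le T$ away from $(x,t)=(0,T)$. Put $\ell=\tau^\beta$ and $h=1/\tau$. Then $\nabla u_d$ is symmetric and
\begin{equation}\label{mono}
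(\pa_t+u_d\cdot\nabla)\tau=-1,\qquad \nabla u_d\ge-\tfrac23\,h\,\mathrm{Id}.
\end{equation}
Moreover, for every $i\ge0$,
\begin{equation}\label{symb}
\ell\approx|x|+(T-t)^\beta,\qquad\rho_d\approx h^2,\qquad 
\frac{|\nabla^i\tau|}{\tau}+\frac{|\nabla^i\rho_d|}{h^2}+\frac{|\nabla^iu_d|}{\ell h}\lesssim\ell^{-i}.
\end{equation}
\end{lemma}

\begin{proof}
The map $\xi\mapsto x=\xi\,(T-t+|\xi|^{2k})^{2/3}$ is a diffeomorphism of $\Rb^3$, and \eqref{tau} says that $\tau=T-t+|\xi|^{2k}$. At fixed $\xi$, the velocity is $u_d$ and the acceleration is $-\frac29x\tau^{-2}$. The Jacobian equals
$$\tau\big(\tau+\tfrac{4k}3|\xi|^{2k}\big)=\frac{2}{3\rho_d}.$$
This gives the continuity equation. It also shows that the mass in the ball of radius $|x|$ is $\frac{8\pi}9|\xi|^3$. The field of this mass is $\frac29|\xi|^3x/|x|^3=\frac29x\tau^{-2}$, which gives the other two equations.

The first identity in \eqref{mono} is now clear. The second follows from $\nabla u_d=-\frac23h(\mathrm{Id}-h\,x\otimes\nabla\tau)$, because $\tau$ is radially nondecreasing.

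Smoothness follows from \eqref{tau} and the implicit function theorem. Finally, under the scaling $(x,T-t)\mapsto(a^\beta x,a(T-t))$, the functions $\tau,\rho_d,u_d$ are homogeneous of degrees $1,-2,\beta-1$. The set $\{\tau=1,\ t\le T\}$ is compact, so \eqref{symb} follows.
\end{proof}

By homogeneity, $\rho_d=(T-t)^{-2}R(y)$ and $u_d=(T-t)^{\beta-1}U(y)$, where $y=x/(T-t)^\beta$ and $(R,U)$ is the value of $(\rho_d,u_d)$ at $T-t=1$.

\section{Linearized problem and bootstrap regime}\label{sec3}

The symbol $\nabla^if$ denotes the full tensor of derivatives of order $i$. Constants $C$, and those implied by $\lesssim$, do not depend on $T$, $t$ or the data. Constants written $C_0$ are in addition independent of the order of differentiation. We put $\omega=1-\frac1\beta$, so that $\ell h=\ell^\omega$. Since $\beta_*\le1$, our choice of $\sigma$ gives
\begin{equation}\label{sig}
0<2\sigma<\tfrac1\beta-1<\tfrac12 .
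\end{equation}

\subsection{The weighted setting}
We use two backgrounds $(\tau,\bar\rho,\bar u)$. On $\Rb^3$ we take the dust solution itself. On $\Tb^3$, with $T\le1$, we fix a cut-off $\chi$ equal to $1$ for $|x|\le2$ and supported in $\{|x|<3\}$. We then set
$$\log\bar\rho=\chi\log\rho_d,\qquad\bar u=\chi u_d,$$
and replace $\tau$ by $\chi\tau+1-\chi$. In both cases we write
$$\ell=\tau^\beta,\qquad h=1/\tau,\qquad\bar\phi=\log\bar\rho,\qquad\bar D=\pa_t+\bar u\cdot\nabla.$$
The bounds \eqref{symb} hold for both backgrounds. On $\Tb^3$, \eqref{mono} holds for $|x|\le2$. For $|x|\ge2$ we have $\tau\approx1$, and all derivatives of the background are bounded.

Define
$$|f|_{j,a}^2=\int\ell^{2j-2a-3}|\nabla^jf|^2\,dx,\qquad\|f\|_{j,a}^2=\sum_{i=0}^j|f|_{i,a}^2 .$$
The Sobolev inequality on balls of radius $c\,\ell(x)$, with $c$ small, gives
\begin{equation}\label{sob}
\ell^i|\nabla^if|\lesssim\ell^a\|f\|_{j,a}\qquad(i\le j-2).
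\end{equation}
Since $|\nabla\ell|\lesssim1$, integration by parts gives $|f|_{i,a}^2\lesssim|f|_{i-1,a}(|f|_{i,a}+|f|_{i+1,a})$. Hence, for every $\eta>0$,
\begin{equation}\label{interp}
\|f\|_{j-1,a}\le\eta|f|_{j,a}+C_\eta\|f\|_{0,a}.
\end{equation}
On $\Rb^3$, the operator $\nabla\Delta^{-1}$ is convolution with $x/(4\pi|x|^3)$. On $\Tb^3$, it acts on $f-\langle f\rangle$.

\begin{lemma}[The gravitational field]\label{ell}
Let $-3<a<-1$ and $g=\nabla\Delta^{-1}f$. On both domains,
$$\|g\|_{j,a+1}\lesssim\|f\|_{j-1,a}\quad(j\ge1),\qquad |g|_{j,a+1}^2\le2|f|_{j-1,a}^2+C\|f\|_{j-2,a}^2\quad(j\ge2).$$
\end{lemma}

\begin{proof}
By density we may take $f$ smooth with compact support. The kernel of $\nabla\Delta^{-1}$ is bounded by a multiple of $K=\operatorname{dist}(x,x')^{-2}$. By \eqref{symb},
$$\int K\,\ell(x')^p\,dx'\lesssim\ell(x)^{p+1}\qquad\text{for }-3<p<-1.$$
Taking $p=a$ and using the Cauchy--Schwarz inequality, we get $|g|^2\lesssim\ell^{a+1}\int K\ell^{-a}f^2\,dx'$. Multiply by $\ell^{-2a-5}$, integrate, and use the kernel bound with $p=-a-4$. This gives $\|g\|_{0,a+1}\lesssim\|f\|_{0,a}$. On $\Tb^3$ we also have $\|\langle f\rangle\|_{0,a}\lesssim\|f\|_{0,a}$, because $-3<a<0$.

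If $G$ is curl-free and $w$ is a power of $\ell$, two integrations by parts give
$$\int w|\nabla G|^2\le\int w(\dv G)^2+C\int w\ell^{-1}|G||\nabla G|.$$
Apply this to the derivatives of $g$ of order $j-1$ and use Young's inequality. We obtain $|g|_{j,a+1}^2\le2|\dv g|_{j-1,a}^2+C|g|_{j-1,a+1}^2$. Both claims follow by induction.
\end{proof}

\subsection{Linearization}
Write a solution of \eqref{NSP} as
$$\phi:=\log\rho=\bar\phi+\psi,\qquad u=\bar u+v,\qquad\vep=(\psi,v).$$
Put $c^2=A\gamma\rho^{\gamma-1}$ and $\nu=\mu\rho^{\delta-1}$. The linearized dust operator is
$$\Ls\vep=\Big(\bar D\psi+\dv v+v\cdot\nabla\bar\phi,\ \ \bar Dv+v\cdot\nabla\bar u+\nabla\Delta^{-1}(\bar\rho\psi)\Big).$$
System \eqref{NSP} becomes
\begin{equation}\label{eqeps}
\Ls\vep=-v\cdot\nabla\vep+(F_1,F_2)+\big(0,\ \Pc-\nabla\Delta^{-1}Q\big),
\end{equation}
where
\begin{gather*}
\Pc=-c^2\nabla\phi+\nu\big(\dv S(u)+\delta S(u)\nabla\phi\big),\qquad Q=\bar\rho\,(e^\psi-1-\psi),\\
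F_1=-\bar D\bar\phi-\dv\bar u,\qquad F_2=-\bar D\bar u-\nabla\Delta^{-1}\bar\rho .
\end{gather*}
For an integer $j\ge4$ and $0<q<\frac12$, define the densities
$$e_0=\ell^{-2q-3}\Big(\psi^2+\frac{|v|^2}{(\ell h)^2}\Big),\qquad 
e_j=\ell^{-2q-3}\Big(\ell^{2j-2}|\nabla^{j-1}\psi|^2+\frac{\ell^{2j}|\nabla^jv|^2}{(\ell h)^2}\Big).$$
Let $\tn{\vep}_{j,q}^2=\int(e_0+e_j)$, and let $(\cdot,\cdot)_{j,q}$ be the associated scalar product. By \eqref{interp}, this norm is equivalent to $\|\psi\|_{j-1,q}+\|v\|_{j,\omega+q}$.

\begin{lemma}[Weighted damping]\label{damp}
There is $n\ge4$ such that the following holds for $j\ge n$ and $0<q<\frac12$. Every smooth $\vep(x,t)$ on $\Tb^3$ satisfies
$$\frac d{dt}\tn{\vep}_{j,q}^2+\frac j{2k}\int he_j\le2(\Ls\vep,\vep)_{j,q}+C\int he_0+C\tn{\vep}_{j,q}^2 .$$
On $\Rb^3$ the same holds for compactly supported $\vep$, without the last term.
\end{lemma}

\begin{proof}
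Let $w=\ell^{2i+p}$, where $p$ is bounded independently of $i$. For any $f$,
$$\frac d{dt}\int w|\nabla^if|^2=2\int w\nabla^if\cdot\nabla^i\bar Df+\int(\bar Dw+w\dv\bar u)|\nabla^if|^2-2\int w\nabla^if\cdot[\nabla^i,\bar u\cdot\nabla]f .$$
Where \eqref{mono} holds, we have $\bar Dw=-(2i+p)\beta hw$. The commutator contains $i$ terms in which exactly one derivative falls on $\bar u$. By \eqref{mono}, together they contribute at most $\frac{4i}3hw|\nabla^if|^2$. Since $2\beta-\frac43=\frac1k$, we obtain
\begin{equation}\label{transp}
\begin{aligned}
\frac d{dt}\int w|\nabla^if|^2\le{}&2\int w\nabla^if\cdot\nabla^i\bar Df-\Big(\frac ik-C_0\Big)\int hw|\nabla^if|^2\\
&+C\sum_{l<i}\int hw\,\ell^{l-i}|\nabla^lf||\nabla^if|+C\int_{|x|\ge2}w|\nabla^if|^2 .
\end{aligned}
\end{equation}
The last term is present only on $\Tb^3$.

Apply \eqref{transp} to $\psi$ with $i=j-1$ and to $v$ with $i=j$, using the weights in $e_j$. Then express $\bar D\psi$ and $\bar Dv$ through $\Ls\vep$. Put $q'=q+\frac1{2\beta}$, so that $h\ell^{-2q}=\ell^{-2q'}$, and let
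$$Z=\|\psi\|_{j-2,q'}^2+\|v\|_{j-1,\omega+q'}^2 .$$
The local terms of top order are $\nabla^{j-1}\dv v$ and $(\nabla^jv)\cdot\nabla\bar u$. They contribute at most $C_0\int he_j$. By \eqref{symb} and Young's inequality, all other local terms, including the sum in \eqref{transp}, contribute at most $\int he_j+CZ$.

For $g=\nabla\Delta^{-1}(\bar\rho\psi)$ we use Lemma \ref{ell} with $a=q-\frac3{2\beta}\in(-3,-1)$. Its contribution is at most $2|v|_{j,\omega+q'}|g|_{j,a+1}$. Since $a+\frac2\beta=q'$ and $\bar\rho\le C_0\ell^{-2/\beta}$, we have
$$|g|_{j,a+1}^2\le C_0|\psi|_{j-1,q'}^2+C\|\psi\|_{j-2,q'}^2 .$$
So this term contributes at most $C_0\int he_j+CZ$.

In the same way, $\frac d{dt}\int e_0$ differs from the zeroth order part of $2(\Ls\vep,\vep)_{j,q}$ by at most $CZ$. By \eqref{interp}, $CZ\le\int he_j+C\int he_0$. The total coefficient of $\int he_j$ on the right is therefore at most $-\frac jk+C_0$, and it suffices to take $n\ge2kC_0$.
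\end{proof}

We now pass to self-similar variables on $\Rb^3$. Set
$$\Lambda_t\vep(y)=\big(\psi,\ (T-t)^{1-\beta}v\big)\big((T-t)^\beta y\big).$$
Let $X$ be the completion of $C_c^\infty(\Rb^3;\Rb\times\Rb^3)$ for the norm $\tn{\cdot}_{n,2\sigma}$, with the weights taken at $T-t=1$. By homogeneity,
\begin{equation}\label{scal}
\|\Lambda_t\vep\|_X=(T-t)^{2\sigma\beta}\tn{\vep}_{n,2\sigma},\qquad(\pa_s-L)\Lambda_t\vep=(T-t)\Lambda_t\Ls\vep .
\end{equation}
Here $s=-\log(T-t)$ and, with $V=\beta y+U$,
$$L(\psi,v)=-V\cdot\nabla(\psi,v)-\Big(\dv v+v\cdot\nabla\log R,\ \ (1-\beta)v+v\cdot\nabla U+\nabla\Delta^{-1}(R\psi)\Big).$$

\begin{lemma}[Spectral splitting]\label{split}
The operator $L$ generates a strongly continuous semigroup on $X$. There are numbers $\sigma\beta<\kappa<2\sigma\beta$ and $\kappa_-<\kappa<\kappa_+$, a finite rank projection $\Pi$ commuting with the semigroup, and a Euclidean norm $|\cdot|_u$ on $X_u=\Pi X$, such that
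$$\|e^{sL}(1-\Pi)\|\lesssim e^{-\kappa_+s},\qquad\langle Lf,f\rangle_u\ge-\kappa_-|f|_u^2\quad(f\in X_u).$$
There is also a linear map $J:X_u\to C_c^\infty(\Rb^3;\Rb\times\Rb^3)$ with $\Pi J=\mathrm{Id}$.
\end{lemma}

\begin{proof}
We have $|\nabla^iV|\lesssim\langle y\rangle^{1-i}$. Hence composition with the flow of $-V$ is a strongly continuous group on $X$. It preserves $C_c^\infty$, which is therefore a core for its generator $-V\cdot\nabla$. The rest of $L$ is bounded on $X$. This follows from \eqref{symb}, the bound $\ell\ge1$, and Lemma \ref{ell} with $a=2\sigma-\frac1\beta$, which is allowed by \eqref{sig}. So $L$ is a generator, with the same core.

Take $f\in C_c^\infty$ and apply Lemma \ref{damp} to $\vep=\Lambda_t^{-1}f$ at $T-t=1$, with $(j,q)=(n,2\sigma)$. By \eqref{scal},
$$4\sigma\beta\|f\|_X^2\le-2\langle Lf,f\rangle_X+C\int he_0 .$$
Since $h\to0$ at infinity, Rellich's theorem shows that $\frac C2\int he_0=\langle\mathcal Kf,f\rangle_X$ for a compact operator $\mathcal K$. It follows that $\|e^{s(L-\mathcal K)}\|\le e^{-2\sigma\beta s}$.

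We use the following standard result \cite[Sections IV.2 and V.3]{EN}. Suppose that $\|e^{s(L-\mathcal K)}\|\le e^{-bs}$ with $\mathcal K$ compact, and let $b'<b$. Then the spectrum of $L$ in $\{\operatorname{Re}z\ge-b'\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace, the semigroup has growth bound less than $-b'$.

Choose $\kappa\in(\sigma\beta,2\sigma\beta)$ such that no eigenvalue has real part $-\kappa$. Let $\Pi$ be the spectral projection for $\{\operatorname{Re}z>-\kappa\}$; it is real because $L$ is. The norm $|\cdot|_u$ is obtained from the Jordan form of $L$ on $X_u$. Finally, $\Pi(C_c^\infty)$ is a dense subspace of the finite dimensional space $X_u$, hence equal to it. This gives $J$.
\end{proof}

\subsection{Bootstrap regime}
We return to $\Tb^3$. Fix a cut-off $\chi_1$ equal to $1$ for $|x|\le1$ and supported in $\{|x|<2\}$. We regard $\chi_1\vep$ as a function on $\Rb^3$ and put
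$$\zeta(s)=\Lambda_t(\chi_1\vep(t))\in X .$$
Let $m\ge n+4$ be an integer, to be fixed in Lemma \ref{energy}. Define
$$W=\frac{\ell^{2m-2\sigma-3}}{(\ell h)^2},\qquad B=c^2+\nu h,\qquad N^2=\tn{\vep}_{m,\sigma}^2+\int WB|\nabla^m\psi|^2 .$$

\begin{definition}[Bootstrap regime]
A smooth solution is \emph{trapped} on an interval $I\subset[0,T)$ containing $0$ if, for all $t\in I$,
\begin{equation}\label{boot}
N(t)\le1\qquad\text{and}\qquad|\Pi\zeta(s)|_u\le e^{-\kappa s}.
\end{equation}
\end{definition}

The constants are chosen in the order $n$, $\kappa$, $m$, $T$, $r_0$.

\subsection{Existence of trapped solutions}
Let $s_0=-\log T$ and let $\vep_0=(\psi_0,v_0)$ be smooth. For fixed $T$, the weighted norms are equivalent to the usual ones. So we can choose $r_0=r_0(T)$ such that $\|\vep_0\|_{H^m}\le r_0$ implies
$$\|\Lambda_0(\chi_1\vep_0)\|_X\le T^\kappa,\qquad\|\psi_0\|_{m,\sigma}+\|v_0\|_{m,\omega+\sigma}\le T^{\kappa-\sigma\beta}.$$
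For $d$ in the ball $\mathcal B=\{d\in X_u:|d|_u\le T^\kappa\}$, we take the data
\begin{equation}\label{data}
\vep(0)=\vep_0+\Lambda_0^{-1}J\big(d-\Pi\Lambda_0(\chi_1\vep_0)\big).
\end{equation}
For small $T$ the second term is supported in $\{|x|<1\}$, so $\Pi\zeta(s_0)=d$. By scaling, the norm $\|\cdot\|_{m,\sigma}\times\|\cdot\|_{m,\omega+\sigma}$ of this term is $O(T^{\kappa-\sigma\beta})$. Thus $\psi(0)$ is bounded by \eqref{sob}, and $B\lesssim(\ell h)^2$ at $t=0$ by \eqref{beta}. Therefore
\begin{equation}\label{init}
\|\zeta(s_0)\|_X\lesssim T^\kappa,\qquad N(0)\lesssim T^{\kappa-\sigma\beta}.
\end{equation}

In the variables $(\phi,u)$, system \eqref{NSP} is symmetrizable hyperbolic if $\mu=0$ and hyperbolic--parabolic if $\mu>0$. The gravitational term is of lower order. We use the classical local theory for such systems \cite{Maj,VH}. Smooth data give a unique smooth solution, which depends continuously on the data on compact time intervals. It can be continued as long as $\|(\phi,u)\|_{H^m}$ stays bounded. Since $B\ge c^2>0$, the bound $N\le1$ controls this norm on any interval that stays away from $T$.

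\begin{proposition}[Existence of trapped solutions]\label{exist}
If $T$ is small and $\|\vep_0\|_{H^m}\le r_0$, there is $d\in\mathcal B$ such that the solution with data \eqref{data} exists and is trapped on $[0,T)$.
\end{proposition}

The proof rests on the next statement, which is proved in Section \ref{sec4}.

\begin{proposition}[Reduction to finite dimension]\label{reduce}
Let $T$ be small, and let a solution with data \eqref{data} be trapped on $[0,t_1]$. Then $N\le\frac12$ on $[0,t_1]$. Moreover, at any time in $[0,t_1]$ at which $|\Pi\zeta|_u=e^{-\kappa s}$,
$$\frac d{ds}\big(e^{2\kappa s}|\Pi\zeta|_u^2\big)>0 .$$
\end{proposition}

\begin{proof}[Proof of Proposition \ref{exist}]
By \eqref{init}, the bounds \eqref{boot} hold at $t=0$. Let $t_*(d)$ be the supremum of the times $t<T$ such that the solution exists and is trapped on $[0,t]$. Suppose that $t_*(d)<T$ for every $d\in\mathcal B$.

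The solution then extends beyond $t_*$. By Proposition \ref{reduce}, both inequalities in \eqref{boot} are strict before $t_*$. The second one is an equality at $t_*$ and fails immediately afterwards. By continuous dependence, $t_*$ is a continuous function of $d$. It vanishes on $\pa\mathcal B$.

With $s_*=-\log(T-t_*)$, the map $d\mapsto e^{\kappa(s_*-s_0)}\Pi\zeta(s_*)$ is thus a continuous retraction of $\mathcal B$ onto $\pa\mathcal B$. This contradicts Brouwer's theorem.
\end{proof}

\section{Control of the solution in the bootstrap regime}\label{sec4}

Throughout this section, the solution has data \eqref{data} and is trapped on the time interval considered. Note that $\ell\lesssim1$ on $\Tb^3$.

\subsection{Pointwise bounds and the error}

\begin{lemma}\label{point}
We have
\begin{equation}\label{pw}
\ell^i|\nabla^i\psi|\lesssim\ell^\sigma\quad(i\le m-3),\qquad\ell^i|\nabla^iv|\lesssim\ell^{1+\sigma}h\quad(i\le m-2),
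\end{equation}
and
\begin{equation}\label{small}
B=c^2+\nu h\lesssim\ell^{2+2\sigma}h^2 .
\end{equation}
Moreover,
\begin{equation}\label{err}
\ell^i|\nabla^iF_1|\lesssim\ell^{2\sigma}h,\quad\ \ell^i|\nabla^iF_2|\lesssim\ell^{1+2\sigma}h^2\quad(i\le m),\qquad\ell^i|\nabla^i\Pc|\lesssim\ell^{1+2\sigma}h^2\quad(i\le n).
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{pw} follow from $N\le1$ and \eqref{sob}. In particular $\rho\approx\tau^{-2}$, so
$$\frac{c^2}{(\ell h)^2}\lesssim\tau^{2(2-\gamma-\beta)},\qquad\frac{\nu h}{(\ell h)^2}\lesssim\tau^{2(\frac32-\delta-\beta)}.$$
Both exponents exceed $2\sigma\beta$, which gives \eqref{small}. The bound on $\Pc$ follows from \eqref{symb}, \eqref{pw} and \eqref{small}, since $m\ge n+4$.

By \eqref{sig}, the right-hand sides in \eqref{err} are bounded below. So it remains to show that $F_1$ and $F_2$ are bounded in $C^m(\Tb^3)$. By Lemma \ref{lemdust}, $F_1$ and $\bar D\bar u+\chi\nabla\Phi_d$ vanish for $|x|\le2$, and their derivatives are bounded elsewhere. Normalize $\Phi_d$ to vanish on $\{|x|=3\}$. The function $\Delta^{-1}\bar\rho-\chi\Phi_d$ has Laplacian
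$$\bar\rho-\chi\rho_d-\langle\bar\rho\rangle-2\nabla\chi\cdot\nabla\Phi_d-\Phi_d\Delta\chi .$$
This expression is constant for $|x|\le2$. It is bounded with all its derivatives, because $\frac2\beta<3$ makes $\langle\bar\rho\rangle$ bounded. Hence $\nabla\Delta^{-1}\bar\rho-\chi\nabla\Phi_d$ is bounded in $C^m$, and so is $F_2$.
\end{proof}

\subsection{Dynamics of the low modes}

\begin{lemma}\label{low}
We have $\|\pa_s\zeta-L\zeta\|_X\lesssim e^{-2\sigma\beta s}$ and $\|\zeta(s)\|_X\lesssim e^{-\kappa s}$.
\end{lemma}

\begin{proof}
Let $G=\Ls(\chi_1\vep)$, where $\Ls$ is the operator on $\Rb^3$. By \eqref{scal}, the first claim amounts to $\tn{G}_{n,2\sigma}\lesssim(T-t)^{-1}$. The two backgrounds agree on the support of $\chi_1$, so
$$G=\chi_1\Ls_{\Tb^3}\vep+(\bar u\cdot\nabla\chi_1)\vep+(v\cdot\nabla\chi_1,\ H),\qquad 
H=\nabla\Delta_{\Rb^3}^{-1}(\chi_1\bar\rho\psi)-\chi_1\nabla\Delta_{\Tb^3}^{-1}(\bar\rho\psi).$$

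We first bound $H$. The function $\bar\rho\psi$ is bounded in $L^1$, and in $C^{n+1}$ away from the origin. In $\{|x|<1\}$, the field $H$ is harmonic and bounded in $L^1$. By interior elliptic regularity, $H$ is therefore bounded in $C^n(\{|x|\le3\})$. For $|x|\ge3$ we have $|\nabla^iH|\lesssim|x|^{-2-i}$. Since $\frac2\beta<3$, it follows that $\ell^i|\nabla^iH|\lesssim\ell^{1+2\sigma}h^2$ on $\Rb^3$ for $i\le n$.

Now insert \eqref{eqeps} and use Lemma \ref{point}. Apart from $\chi_1\nabla\Delta^{-1}Q$, every term $(G_1,G_2)$ of $G$ satisfies
$$\ell^i|\nabla^iG_1|\lesssim\ell^{2\sigma}h,\qquad\ell^i|\nabla^iG_2|\lesssim\ell^{1+2\sigma}h^2\qquad(i\le n).$$
Its squared norm is thus at most $C\int h^2\ell^{-3}\lesssim(T-t)^{-2}$. For the remaining term, note that $\ell^i|\nabla^iQ|\lesssim h^2\ell^{2\sigma}$. Lemma \ref{ell} with $a=2\sigma-\frac1\beta$ gives
$$\|\nabla\Delta^{-1}Q\|_{n,\omega+2\sigma}^2\lesssim\|Q\|_{n-1,a}^2\lesssim\int h^2\ell^{-3}\lesssim(T-t)^{-2}.$$
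This proves the first claim.

The function $\zeta$ is smooth and compactly supported in $y$, so Duhamel's formula applies. By Lemma \ref{split} and \eqref{init},
$$\|(1-\Pi)\zeta(s)\|_X\lesssim e^{-\kappa_+(s-s_0)}e^{-\kappa s_0}+\int_{s_0}^se^{-\kappa_+(s-s')}e^{-2\sigma\beta s'}ds'\lesssim e^{-\kappa s}.$$
The component $\Pi\zeta$ is bounded by \eqref{boot}.
\end{proof}

\subsection{Energy estimate with pressure and viscosity}
In the rest of the paper, $e_0$ and $e_m$ are taken with $q=\sigma$.

\begin{lemma}\label{energy}
If $m$ is large enough, then
$$\frac d{dt}N^2\le C\Big(N^2+\int he_0+(T-t)^{\sigma\beta-1}\Big).$$
\end{lemma}

\begin{proof}
Introduce
$$\ef=\ell^{-2\sigma-3}\Big(\sum_{i<m}\ell^{2i}|\nabla^i\psi|^2+\sum_{i\le m}\frac{\ell^{2i}|\nabla^iv|^2}{(\ell h)^2}\Big)+WB|\nabla^m\psi|^2,\qquad\Vc=\int W\nu|\nabla^{m+1}v|^2 .$$
By \eqref{interp},
\begin{equation}\label{eall}
\int\ef\lesssim N^2,\qquad\int h\ef\lesssim\int he_m+\int hWB|\nabla^m\psi|^2+\int he_0 .
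\end{equation}
We call a quantity \emph{negligible}, and denote it by $\Nc$, if for every $\eta>0$ it is bounded by
$$\eta\int h\ef+C_\eta\big(N^2+(T-t)^{\sigma\beta-1}\big).$$
We have $h\ell^\sigma\le\eta h+C_\eta$ and $\int h\ell^{\sigma-3}\lesssim(T-t)^{\sigma\beta-1}$. Hence
\begin{equation}\label{negl}
\int h\ell^\sigma\big(\ef+\ell^{-3}\big)\ \text{ is negligible.}
\end{equation}
Each product in the Leibniz expansions below carries at most $m+2$ derivatives. Since $m\ge8$, at most one factor is not covered by \eqref{pw}. All other factors are estimated pointwise.

\smallskip
\noindent\textit{Step 1: the dust terms.} Apply Lemma \ref{damp} with $(j,q)=(m,\sigma)$ and insert \eqref{eqeps}. The terms $F_1$ and $F_2$, and the zeroth order pairing with $\Pc$, are negligible by \eqref{err} and \eqref{negl}.

In $(v\cdot\nabla\vep,\vep)_{m,\sigma}$, we integrate by parts in the terms where all derivatives fall on $\nabla\vep$. For each weight $w$ involved, \eqref{pw} gives $|\dv(wv)|\lesssim h\ell^\sigma w$. The other terms also gain a factor $h\ell^\sigma$ from \eqref{pw}. So this pairing is $O(\int h\ell^\sigma\ef)$.

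By Lemma \ref{ell} with $a=\sigma-\frac3{2\beta}$, the pairing with $\nabla\Delta^{-1}Q$ is at most
$$C\Big(\int h\ef\Big)^{1/2}\|Q\|_{m-1,a}\lesssim\Big(\int h\ef\Big)^{1/2}\Big(\int h\ell^{2\sigma}\ef\Big)^{1/2},$$
which is negligible. Therefore
\begin{equation}\label{s1}
\frac d{dt}\tn{\vep}_{m,\sigma}^2+\frac m{2k}\int he_m\le I+C\int he_0+\Nc,\qquad I=2\int W\nabla^mv\cdot\nabla^m\Pc .
\end{equation}

\smallskip
\noindent\textit{Step 2: pressure and viscosity.} Since $\dv S(v)=\Delta v+(1+\lambda)\nabla\dv v$, we have
$$\nabla^m\Pc=-c^2\nabla\nabla^m\psi+\nu\big(\Delta+(1+\lambda)\nabla\dv\big)\nabla^mv+\delta\nu S(u)\nabla\nabla^m\psi+O\Big(\frac\nu\ell|\nabla^{m+1}v|\Big)+\mathcal R,$$
where
$$|\mathcal R|\lesssim\frac B\ell|\nabla^m\psi|+\frac B{\ell^{m+1}}\Big(1+\sum_{i<m}\ell^i|\nabla^i\psi|\Big)+\frac\nu{\ell^{m+2}}\sum_{i\le m}\ell^i|\nabla^iv| .$$
By \eqref{small}, $W^{1/2}|\mathcal R|\lesssim h\ell^\sigma(\ef+\ell^{-3})^{1/2}$. So $\mathcal R$ gives a negligible contribution to $I$.

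We integrate by parts once in the second and third terms. We use $1+\lambda>0$, together with
$$|\nabla(W\nu)|\lesssim W\nu/\ell,\qquad|\nabla S(u)|\lesssim h/\ell,\qquad|S(u)|\le C_0h+Ch\ell^\sigma.$$
The second term produces at most $-2\Vc$, and the third at most $C_0\int W\nu h|\nabla^m\psi||\nabla^{m+1}v|$. The errors, including the term $O(\cdot)$ above, are bounded by
$$C\int W\nu\Big(\ell^{-1}|\nabla^mv||\nabla^{m+1}v|+\ell^{-1}h|\nabla^mv||\nabla^m\psi|+h\ell^\sigma|\nabla^m\psi||\nabla^{m+1}v|\Big).$$
By Young's inequality and \eqref{small}, this is at most $\frac12\Vc+C\int h\ell^\sigma\ef$. Thus
\begin{equation}\label{s2}
I\le-2\int Wc^2\,\nabla^mv\cdot\nabla\nabla^m\psi-\frac32\Vc+C_0\int W\nu h|\nabla^m\psi||\nabla^{m+1}v|+\Nc .
\end{equation}

\smallskip
\noindent\textit{Step 3: the highest derivative of the density.} The continuity equation gives
$$(\pa_t+u\cdot\nabla)c^2=(1-\gamma)c^2\dv u,\qquad(\pa_t+u\cdot\nabla)\nu=(1-\delta)\nu\dv u.$$
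With \eqref{mono} and \eqref{pw}, this yields $|\bar DB|\le(C_0h+Ch\ell^\sigma)B$. So the computation leading to \eqref{transp} applies to $f=\psi$ with $i=m$ and the weight $WB$. We insert
$$\bar D\psi=-\dv v-v\cdot\nabla\bar\phi-v\cdot\nabla\psi+F_1 .$$
By \eqref{small},
$$(WB)^{1/2}\lesssim\ell^\sigma\cdot\ell^{m-\sigma-3/2}.$$
Hence each term with at most $m-1$ derivatives of $\psi$ and at most $m$ derivatives of $v$ gains a factor $\ell^\sigma$, and is negligible by \eqref{negl}. This covers $\nabla^m(v\cdot\nabla\bar\phi)$, $\nabla^mF_1$ and the lower order commutators. The terms $v\cdot\nabla\nabla^m\psi$ and $\nabla v\,\nabla^m\psi$ are treated as in Step 1. We find
\begin{equation}\label{s3}
\frac d{dt}\int WB|\nabla^m\psi|^2+\Big(\frac mk-C_0\Big)\int hWB|\nabla^m\psi|^2\le-2\int W(c^2+\nu h)\nabla^m\psi\cdot\nabla^m\dv v+\Nc .
\end{equation}

\smallskip
\noindent\textit{Step 4: conclusion.} Add \eqref{s1} and \eqref{s3}, and use \eqref{s2}. After an integration by parts, the two terms containing $c^2$ combine into a term bounded by
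$$2\int|\nabla(Wc^2)||\nabla^mv||\nabla^m\psi|\lesssim\int\frac c\ell\,\ef\lesssim\int h\ell^\sigma\ef .$$
This is negligible. The two terms containing $\nu h$ are bounded by
$$C_0\int W\nu h|\nabla^m\psi||\nabla^{m+1}v|\le\Vc+C_0\int hWB|\nabla^m\psi|^2 .$$
We arrive at
$$\frac d{dt}N^2+\frac m{2k}\int he_m+\Big(\frac mk-C_0\Big)\int hWB|\nabla^m\psi|^2\le C\int he_0+\Nc .$$
Since $C_0$ does not depend on $m$, we may fix $m$ with $\frac mk-C_0\ge1$. We then take $\eta$ small and use \eqref{eall} to absorb the term $\eta\int h\ef$ in $\Nc$.
\end{proof}

\subsection{Proof of Proposition \ref{reduce} and Theorem \ref{main}}

\begin{proof}[Proof of Proposition \ref{reduce}]
For $|x|\ge1$ the function $h$ is bounded. For $|x|\le1$ we have $\vep=\chi_1\vep$ and
$$h\ell^{2\sigma}=\tau^{2\sigma\beta-1}\le(T-t)^{2\sigma\beta-1}.$$
By \eqref{scal} and Lemma \ref{low},
$$\int he_0\lesssim N^2+(T-t)^{-2\sigma\beta-1}\|\zeta\|_X^2\lesssim N^2+(T-t)^{2(\kappa-\sigma\beta)-1}.$$
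Recall that $\kappa>\sigma\beta$. Lemma \ref{energy}, Gronwall's inequality and \eqref{init} now give
$$N^2\lesssim T^{2(\kappa-\sigma\beta)}+T^{\sigma\beta}.$$
Hence $N\le\frac12$ when $T$ is small.

At a time when $|\Pi\zeta|_u=e^{-\kappa s}$, Lemmas \ref{split} and \ref{low} give
$$\frac12\frac d{ds}\big(e^{2\kappa s}|\Pi\zeta|_u^2\big)\ge\kappa-\kappa_--Ce^{-(2\sigma\beta-\kappa)s}.$$
This is positive when $T$ is small, because $\kappa<2\sigma\beta$ and $s\ge-\log T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(\rho_*,u_*)=(\bar\rho,\bar u)|_{t=0}$, $Y=\Lambda_0^{-1}JX_u$ and $n_*=\dim X_u$. Proposition \ref{exist} provides a solution with data of the required form, which is smooth and trapped on $[0,T)$.

For $|x|\le1$ the background is $(\rho_d,u_d)$, so \eqref{pw} with $i=0$ is \eqref{profile}. This proves (ii).

For (i), note that $\tau\ge T-t$ and $\rho_d\le\frac23\tau^{-2}$, with equality in both at $x=0$. Thus, for $|x|\le1$,
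$$\rho\le\tfrac23\tau^{-2}+C\tau^{\sigma\beta-2}\le\tfrac23(T-t)^{-2}+C(T-t)^{\sigma\beta-2}.$$
At $x=0$ we have $(T-t)^2\rho=\frac23+O((T-t)^{\sigma\beta})$. For $|x|\ge1$ the density is bounded. This proves (i).

On compact subsets of $\Tb^3\setminus\{0\}$, \eqref{pw} bounds $(\phi,u)$ in $C^{m-3}$. Since the mass is conserved, $\nabla\Phi$ is bounded in $C^1$ there. The equations then bound $\pa_t(\phi,u)$ in $C^1$ on these sets. So $(\rho,u)(t)$ converges in $C^1_{\rm loc}(\Tb^3\setminus\{0\})$, and the origin is the only blowup point.

Finally, at $t=T$ equation \eqref{tau} gives $\tau=|x|^{1/\beta}$, where $\frac1\beta=\frac{6k}{4k+3}$. Hence
$$\rho_d(x,T)=\frac2{4k+3}|x|^{-2/\beta},\qquad u_d(x,T)=-\frac23\,x\,|x|^{-1/\beta}.$$
Letting $t\to T$ in \eqref{profile} gives (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, Forum Math. Pi 13 (2025).

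\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, \emph{Non-radial implosion for compressible Euler and Navier--Stokes in $\Tb^3$ and $\Rb^3$}, arXiv:2310.05325.

\bibitem{CLZ} G.-Q. G. Chen, L. Liu, S. Zhu, \emph{Development of implosions of solutions to the three-dimensional degenerate compressible Navier--Stokes equations}, arXiv:2603.10141.

\bibitem{EN} K.-J. Engel, R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{GW} P. Goldreich, S. Weber, \emph{Homologously collapsing stellar cores}, Astrophys. J. 238 (1980).

\bibitem{GHJ1} Y. Guo, M. Had\v zi\'c, J. Jang, \emph{Continued gravitational collapse for Newtonian stars}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{GHJ2} Y. Guo, M. Had\v zi\'c, J. Jang, \emph{Larson--Penston self-similar gravitational collapse}, Comm. Math. Phys. 386 (2021).

\bibitem{GHJS1} Y. Guo, M. Had\v zi\'c, J. Jang, M. Schrecker, \emph{Gravitational collapse for polytropic gaseous stars: self-similar solutions}, Arch. Ration. Mech. Anal. 246 (2022).

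\bibitem{GHJS2} Y. Guo, M. Had\v zi\'c, J. Jang, M. Schrecker, \emph{Nonlinear stability of the Larson--Penston collapse}, preprint, 2025.

\bibitem{Hun} C. Hunter, \emph{The instability of the collapse of a self-gravitating gas cloud}, Astrophys. J. 136 (1962).

\bibitem{JT} J. Jang, I. Tice, \emph{Instability theory of the Navier--Stokes--Poisson equations}, Anal. PDE 6 (2013).

\bibitem{LWZ} J. Liu, Y. Wang, T. Zhou, \emph{Finite time blowup for Keller--Segel equation with logistic damping in three dimensions}, arXiv:2504.12231.

\bibitem{LXZ} T. Luo, Z. Xin, H. Zeng, \emph{On nonlinear asymptotic stability of the Lane--Emden solutions for the viscous gaseous star problem}, Adv. Math. 291 (2016).

\bibitem{Maj} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022).

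\bibitem{NNZ} V. T. Nguyen, N. Nouaili, H. Zaag, \emph{Construction of type I-Log blowup for the Keller--Segel system in dimensions 3 and 4}, arXiv preprint, 2023.

\bibitem{Pen} M. V. Penston, \emph{Dynamics of self-gravitating gaseous spheres III}, Mon. Not. R. Astron. Soc. 144 (1969).

\bibitem{San} E. Sandine, \emph{Hunter self-similar implosion profiles for the gravitational Euler--Poisson system}, arXiv preprint.

\bibitem{Tol} R. C. Tolman, \emph{Effect of inhomogeneity on cosmological models}, Proc. Natl. Acad. Sci. USA 20 (1934).

\bibitem{VH} A. I. Vol'pert, S. I. Hudjaev, \emph{On the Cauchy problem for composite systems of nonlinear differential equations}, Math. USSR-Sb. 16 (1972).

\end{thebibliography}

\end{document}
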